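\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\AAA}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
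\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ind}{\operatorname{ind}}

\title[Degrees of cycles and Thom--Sebastiani sums]{Degrees of cycles on hypersurfaces\\ and Thom--Sebastiani sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By results of Koll\'ar and Paulsen, the degrees of the subvarieties of a very general hypersurface satisfy divisibility conditions, provided the degree of the hypersurface is suitably chosen and exponentially large in its dimension. We prove such conditions for degrees that do not depend on the dimension. For every $\varepsilon>0$ there is a set of degrees $d$ of positive density such that, for all $n$, every subvariety of dimension at least $\varepsilon n$ of a very general hypersurface of degree $d$ in $\PP^{n+1}$ has degree divisible by $d$. For a set of degrees of density one, the integral Hodge conjecture fails for cycles of every dimension $k$ with $\varepsilon n\le k<n/2$. These hypersurfaces are Fano when $n$ is large, and there are examples defined over $\QQ$. The proof rests on a formula for the degree of a cycle on a Thom--Sebastiani sum.
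\end{abstract}

\maketitle

\section*{Introduction}

Let $Y\subset\PP^{n+1}$ be a hypersurface of degree $d$, and let $1\le k\le n$. The $k$-th index of $Y$ is the number
$$
\ind_k(Y)=\gcd\{\deg Z\ |\ Z\subset Y \text{ a subvariety of dimension } k\}.
$$
It divides $d$. If $Y$ is smooth over $\CC$ and $k<n/2$, the Lefschetz theorem says that the degree is an isomorphism $H_{2k}(Y,\ZZ)\simeq\ZZ$. All the elements of this group are Hodge classes, and the algebraic ones form the subgroup of index $\ind_k(Y)$. So the integral Hodge conjecture for $k$-cycles on $Y$ is the assertion that $\ind_k(Y)=1$.

Griffiths and Harris \cite{GH} conjectured that, on the contrary, $\ind_1(Y)=d$ for a very general threefold of degree $d\ge6$. Koll\'ar \cite{Tr} found the first examples with $\ind_1(Y)>1$, by specializing $Y$ to a generic projection of a smooth variety; see also \cite{SV}. Van Geemen \cite{Tr} and Debarre, Hulek and Spandaw \cite{DHS} applied this method to abelian threefolds. Totaro \cite{To}, following an idea of Hassett and Tschinkel, obtained examples over $\QQ$. Paulsen \cite{Pa} took unions of such projections and proved that, for each fixed $n\ge 3$, the equality $\ind_1(Y)=d$ holds for a set of degrees of positive density, and the inequality $\ind_1(Y)>1$ for a set of density one.

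In these results $d$ is at least exponential in $n$. Passing from curves to $k$-cycles by linear sections does not change this, since for $k<n/2$ it reduces the dimension by less than a half. In particular the method does not reach the Fano range $d\le n+1$. Voisin \cite[Remark 5.3]{Vo} points out that the algebraicity of the generator of $H_{2k}(Y,\ZZ)$ is not known for general Fano hypersurfaces.

Our main result is that the degree needs to be large only in terms of the \emph{ratio} $n/k$. To state it, fix an integer $a\ge3$. We say that a power $q$ of a prime $p>a+1$ is \emph{$a$-admissible for $d$} if $q>1$ is the largest power of $p$ dividing $d$, and
\begin{equation}\label{adm}
d=s\,q^a+a!\,\delta\qquad\text{for some integers } s\ge0,\ \delta>2^a.
\end{equation}
Condition \eqref{adm} is automatic when $d\ge a!\,(q^a+2^a)$. Put
$$
k_a(n)=2\left\lceil\frac{n+2}{a+2}\right\rceil-1 .
$$

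\emph{Suppose first that $Y$ is very general of degree $d$ in $\PP^{n+1}$.}

1. If $q$ is $a$-admissible for $d$, then $q$ divides $\ind_k(Y)$ for all $n$ and all $k\ge k_a(n)$ (Theorem \ref{main}).

2. For every $\varepsilon>0$ there is a set of degrees of positive lower density for which $\ind_k(Y)=d$, for all $n$ and all $k\ge\varepsilon n$ (Corollary \ref{full}). This is the divisibility predicted by Griffiths and Harris, on hypersurfaces of fixed degree and arbitrary dimension.

3. For every $\varepsilon>0$ there is a set of degrees of density one for which the integral Hodge conjecture fails for $k$-cycles on $Y$, for all $n$ and all $k$ with $\varepsilon n\le k<n/2$ (Corollary \ref{ihc}). So the failure extends over almost the whole range $k<n/2$.

4. The degrees can be made explicit. For $k\ge 2\lceil (n+2)/5\rceil-1$, the index is divisible by $5$ if $d=60$, and is equal to $d$ if $d=7315$ (Example \ref{small}).

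\emph{Suppose now that the base field is $\QQ$.}

5. For all $a$, $d$ and $n$ there is a smooth hypersurface over $\QQ$ whose complex subvarieties satisfy the conclusion of 1 (Theorem \ref{overQ}). Hence the statements 2--4 are also realized over $\QQ$, and the integral Tate conjecture fails in the same range.

The new ingredient is a way to assemble small examples into large ones without raising the degree. We specialize $Y$ to a sum $f_1(x_1)+\dots+f_r(x_r)=0$ of forms in disjoint sets of variables. Equivariant localization, applied to the graph of $(f_1,\dots,f_r)$, expresses $d^{r-1}\deg Z$ in terms of intersection numbers on products of the hypersurfaces $f_i=0$, whenever $\dim Z\ge2r-1$ (Proposition \ref{formula}). For the $f_i$ we take the forms of Koll\'ar, van Geemen and Paulsen, built from $r$ \emph{independent} abelian varieties. Each summand then contributes a factor $q$. So $q^r$ divides $d^{r-1}\deg Z$, and one factor $q$ is left over.

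The method has limits. It says nothing about prime degrees, or about cubics and quartics. For fixed $d$ it also leaves open the dimensions $k=o(n)$. Some growth of $k$ is necessary, because a hypersurface of degree $d\ge3$ contains a $k$-plane as soon as $(k+1)(n+1-k)\ge\binom{d+k}{k}$, see \cite{DM}. It would be interesting to know where the transition lies between $k\sim n^{1/(d-1)}$ and $k\sim\varepsilon n$.

The paper is arranged as follows. Section \ref{sums} contains the degree formula. In Section \ref{abelian} we study intersection numbers on products of very general abelian varieties. In Section \ref{projections} we project these varieties to hypersurfaces and prove the main theorem. Section \ref{arithmetic} carries the construction over to finite fields and then to $\QQ$. In Section \ref{degrees} we discuss the degrees to which the theorem applies.

A variety is an integral scheme of finite type over an algebraically closed field, and subvarieties are closed. A property of a complex hypersurface holds for a very general one if it holds outside countably many proper closed subsets of the parameter space.

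\section{Cycles on Thom--Sebastiani sums}\label{sums}

In this section the base field is algebraically closed, of any characteristic. Let $V_1,\dots,V_r$ be vector spaces of dimensions $m_i\ge2$, and let $f_i$ be a nonzero form of degree $d$ on $V_i$. We denote by $X_i\subset\PP(V_i)$ its zero locus and by $H_i$ the hyperplane class of $\PP(V_i)$. The Thom--Sebastiani sum of the $X_i$ is the hypersurface
$$
X=\{f_1(x_1)+\dots+f_r(x_r)=0\}\subset\PP(V),\qquad V=V_1\oplus\dots\oplus V_r .
$$
No assumption is made on the singularities. For $I\subset\{1,\dots,r\}$ we write
$$
X_I=\prod_{i\in I}X_i,\qquad H_I=\prod_{i\in I}H_i,
$$
and we use the same notation for other families of schemes and classes.

\begin{proposition}\label{formula}
Let $Z\subset X$ be a subvariety of dimension $k\ge2r-1$. Then there are integral cycles $\alpha_I\in\CH_{|I|}(X_I)$ such that
\begin{equation}\label{degree}
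d^{\,r-1}\deg Z=\sum_{I\ne\varnothing}d^{\,r-|I|}\deg(\alpha_I\cdot H_I).
\end{equation}
\end{proposition}

The proof uses the equivariant Chow groups of $G=\GG_m$, as defined in \cite{EG1}. We have $\CH^*_G(\mathrm{pt})=\ZZ[h]$. We normalize $h$ so that the divisor of a function which is homogeneous of degree $e$ has class $eh$. In the grading by dimension, $\CH_j^G(\mathrm{pt})=0$ for $j>0$. If $G$ acts trivially on a scheme $S$, then $\CH^G_*(S)=\CH_*(S)[h]$. For a smooth projective $G$-variety $P$ and $\gamma\in\CH^*_G(P)$, the localization formula of \cite{EG2} reads
\begin{equation}\label{loc}
\int_P\gamma=\sum_F\int_F\frac{\gamma|_F}{e(N_{F/P})}\qquad\text{in }\QQ[h,h^{-1}],
\end{equation}
where $F$ runs over the components of the fixed locus and $e$ is the equivariant top Chern class.

Let $P_i$ be the projective completion of $V_i$, with homogeneous coordinates $(x_i:w_i)$, and let $G$ act on it by scaling $x_i$. The fixed locus consists of the origin $o_i$ and of the hyperplane $\PP(V_i)=\{w_i=0\}$. The top Chern classes of their normal bundles are $h^{m_i}$ and $H_i-h$. So the fixed components of $P=P_1\times\dots\times P_r$ are the varieties
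$$
F_I=\prod_{i\in I}\PP(V_i)\times\prod_{j\notin I}\{o_j\},\qquad I\subset\{1,\dots,r\}.
$$
Let $T\subset\AAA^r$ be the hyperplane $t_1+\dots+t_r=0$, where each $t_i$ is given degree $d$. Let $C\subset V$ be the affine cone over $Z$. Since $Z\subset X$, the map $(f_1,\dots,f_r)$ sends $C$ to $T$. Denote by
$$
\Gamma\subset P\times T
$$
the closure of the graph of $C\to T$. It is a $G$-invariant subvariety of dimension $k+1$, on which
\begin{equation}\label{graph}
f_i(x_i)=t_iw_i^d,\qquad i=1,\dots,r.
\end{equation}
Let $\gamma\in\CH^G_{k+2-r}(P)$ be the restriction of the class $[\Gamma]$ to $P\times\{0\}$. We compute its restrictions to the fixed components.

\begin{lemma}\label{origin}
The class $\gamma|_{F_\varnothing}$ is $d^{\,r-1}\deg Z$ times a power of $h$.
\end{lemma}

\begin{proof}
The equivariant Chow rings of $V$, $V\times T$ and $V\times\AAA^r$ are identified with $\ZZ[h]$ by restriction to the origin. The class of $C$ in $V$ is $(\deg Z)h^c$, where $c$ is its codimension. The graph of $C\to T$ is cut out in $C\times\AAA^r$ by the $r$ equations $t_i=f_i(x_i)$. So its class in $V\times\AAA^r$ is $(\deg Z)h^c(dh)^r$. The pushforward from $V\times T$ to $V\times\AAA^r$ is the multiplication by $dh$. Hence the class of the graph in $V\times T$ is $(\deg Z)h^c(dh)^{r-1}$.
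\end{proof}

\begin{lemma}\label{infinity}
If $I\ne\varnothing$, then $\gamma|_{F_I}$ is $(dh)^{r-|I|}$ times the pushforward of a class $\beta_I\in\CH_*(X_I)[h]$.
\end{lemma}

\begin{proof}
Let $J$ be the complement of $I$. Choose $i_0\in I$ and take the $t_i$ with $i\ne i_0$ as coordinates on $T$. The open subset $M\subset P\times T$ where $w_j\ne0$ for all $j\in J$ contains $F_I\times\{0\}$, and it is a product
$$
M=M'\times\AAA^J,\qquad M'=\prod_{i\in I}P_i\times\prod_{j\in J}V_j\times\AAA^{I\setminus\{i_0\}}.
$$
Let $\pi:M\to M'$ be the projection. The equations $t_j=f_j(x_j)$, $j\in J$, define an invariant section $\Sigma\subset M$ of $\pi$, of class $(dh)^{|J|}$. By \eqref{graph}, $\Gamma\cap M$ is contained in $\Sigma$. So $\Gamma'=\pi(\Gamma\cap M)$ is a subvariety of $M'$, and $\Gamma\cap M$ is cut out in $\Gamma'\times\AAA^J$ by these $|J|$ equations. It follows that
$$
[\Gamma]|_M=(dh)^{|J|}\,\pi^*[\Gamma'].
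$$
The map $\pi$ embeds $F_I\times\{0\}$ as a smooth closed subvariety of $M'$, which we still call $F_I$. Thus $\gamma|_{F_I}=(dh)^{|J|}[\Gamma']|_{F_I}$. By the refined Gysin map, $[\Gamma']|_{F_I}$ is the pushforward of an equivariant class supported on $\Gamma'\cap F_I$.

A point of $\Gamma'\cap F_I$ is the image of a point of $\Gamma$ with $w_i=0$ for all $i\in I$. By \eqref{graph} it satisfies $f_i(x_i)=0$ for all $i\in I$, so it lies in $X_I$. As $G$ acts trivially on $X_I$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formula}]
Let $\xi_i\in\CH^1_G(P_i)$ be the class of the closure of a linear hyperplane of $V_i$. It restricts to $h$ at $o_i$ and to $H_i$ on $\PP(V_i)$. The class $\gamma\,\xi_1\cdots\xi_r$ has dimension $k+2-2r>0$, hence
$$
\int_P\gamma\,\xi_1\cdots\xi_r=0 .
$$
We expand the left hand side by \eqref{loc} and then set $h=1$. By Lemma \ref{origin}, the contribution of $F_\varnothing$ is $d^{\,r-1}\deg Z$. By Lemma \ref{infinity}, the contribution of $F_I$ for $I\ne\varnothing$ is
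$$
d^{\,r-|I|}\int_{X_I}\beta_I|_{h=1}\cdot H_I\cdot\prod_{i\in I}(H_i-1)^{-1}.
$$
Here $(H_i-1)^{-1}=-(1+H_i+H_i^2+\cdots)$ has integer coefficients. So \eqref{degree} holds if we take for $\alpha_I$ the component of dimension $|I|$ of $-\beta_I|_{h=1}\cdot\prod_{i\in I}(H_i-1)^{-1}$.
\end{proof}

The formula suggests the following notion.

\begin{definition}
Let $S_1,\dots,S_r$ be projective schemes with line bundles $L_1,\dots,L_r$, and let $q$ be a positive integer. The family $(S_i,L_i)$ is \emph{$q$-divisible} if $q^{|I|}$ divides $\deg(\alpha\cdot L_I)$ for every nonempty $I\subset\{1,\dots,r\}$ and every $\alpha\in\CH_{|I|}(S_I)$.
\end{definition}

\begin{theorem}\label{sum}
Let $q$ be a divisor of $d$ which is prime to $d/q$. If the family $(X_i,H_i)$ is $q$-divisible, then $q$ divides the degree of every subvariety $Z\subset X$ of dimension at least $2r-1$.
\end{theorem}

\begin{proof}
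Every term on the right hand side of \eqref{degree} is divisible by $q^r$. Hence $q$ divides $(d/q)^{r-1}\deg Z$.
\end{proof}

\begin{remark}
It is not enough to assume that $q$ divides the degrees of the curves on each $X_i$. If $r=2$, $V_2=V_1$ and $f_2=-f_1$, then $X$ contains the linear space $x_1=x_2$, whatever $f_1$ is.
\end{remark}

\section{Products of abelian varieties}\label{abelian}

Fix $a\ge3$ and a positive integer $\delta$. Let $(A,L)$ be a complex abelian variety of dimension $a$ with a polarization of type $(1,\dots,1,\delta)$. Then $L^a=a!\,\delta$, and the lattice $\Lambda=H^1(A,\ZZ)$ has a basis $x_1,\dots,x_a,y_1,\dots,y_a$ in which
$$
L=x_1\wedge y_1+\dots+x_{a-1}\wedge y_{a-1}+\delta\,x_a\wedge y_a .
$$
Let $\Sp\subset\GL(\Lambda_\QQ)$ be the stabilizer of $L$, considered as an algebraic group over $\QQ$. We put
$$
\tau=L-a\delta\,x_a\wedge y_a\in H^2(A,\ZZ),
$$
so that $L-\tau$ is divisible by $\delta$.

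\begin{lemma}\label{torus}
There is a split torus $\TT\subset\Sp$ such that $\tau$ has no component of weight zero in the $\TT$-module $\wedge^2\Lambda_\QQ$.
\end{lemma}

\begin{proof}
Let $U\subset\Lambda_\QQ$ be the span of the $x_j$. Identify $U^*$ with the span of the $y_j$, so that $y_1,\dots,y_{a-1},\delta y_a$ is the dual basis. This embeds $\GL(U)$ in $\Sp$, and $\End(U)=U\otimes U^*$ in $\wedge^2\Lambda_\QQ$. Then $L$ is the identity, and $\tau$ is the diagonal matrix $(1,\dots,1,1-a)$, of trace zero. Over a field of characteristic zero, a matrix of trace zero is conjugate to one with zeros on the diagonal. Take for $\TT$ the diagonal torus of $\GL(U)$ in such a basis.
\end{proof}

Consider now $r$ such polarized abelian varieties $(A_i,L_i)$, with chosen bases and with the corresponding classes $\tau_i$. For nonempty $I$ set
\begin{equation}\label{uI}
u_I=\bigotimes_{i\in I}L_i-\bigotimes_{i\in I}(L_i-\tau_i)\ \in\ \bigotimes_{i\in I}H^2(A_i,\ZZ).
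\end{equation}
This class has two properties. First, the second term of \eqref{uI} is divisible by $\delta^{|I|}$. Second, $u_I$ is a signed sum of pure tensors, each having at least one factor $\tau_i$. By Lemma \ref{torus}, $u_I$ therefore has no component of weight zero for the torus $\TT^r\subset\Sp^r$.

\begin{proposition}\label{hodge}
If $(A_i,L_i)_{1\le i\le r}$ is a very general point of the $r$-th power of the moduli space, then this family is $\delta$-divisible.
\end{proposition}

\begin{proof}
The families with chosen bases are parameterized by $\mathfrak H^r$, where $\mathfrak H$ is the Siegel upper half space. A point $z\in\mathfrak H^r$ defines a circle $C_z\subset\Sp(\RR)^r$, which acts by $e^{\sqrt{-1}(b-c)\theta}$ on classes of Hodge type $(b,c)$. These circles form one conjugacy class. So they generate a connected normal subgroup of $\Sp(\RR)^r$ with nontrivial projection to each factor. Such a subgroup is the whole group.

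For a rational linear form $\lambda$ on $\bigotimes_{i\in I}\wedge^2\Lambda_\QQ$, the set of $z$ such that $C_z$ fixes $\lambda$ is a closed analytic subset of $\mathfrak H^r$. Choose $z$ outside all of these countably many subsets that are proper. Then every rational form fixed by $C_z$ is fixed by all the circles, hence by $\Sp^r$.

Let $\alpha\in\CH_{|I|}(A_I)$. The form $\lambda(u)=\int_\alpha u$ is integral on $\bigotimes_{i\in I}H^2(A_i,\ZZ)$, and it is fixed by $C_z$ because $\alpha$ is algebraic. So it is fixed by $\TT^r$, and $\lambda(u_I)=0$. It follows that
$$
\deg(\alpha\cdot L_I)=\lambda\Big(\bigotimes_{i\in I}(L_i-\tau_i)\Big)\in\delta^{|I|}\ZZ .\qedhere
$$
\end{proof}

\section{Generic projections and their sums}\label{projections}

To turn abelian varieties into hypersurfaces we need two known results.

\begin{theorem}[{Debarre--Hulek--Spandaw \cite[Corollary 25]{DHS}}]\label{dhs}
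If $\delta>2^a$, a polarization of type $(1,\dots,1,\delta)$ on a general complex abelian variety of dimension $a$ is very ample.
\end{theorem}

\begin{theorem}[Mather \cite{Ma}, see also \cite{BE}]\label{mather}
Let $B\subset\PP^N$ be a smooth projective variety of dimension $a<N$ over an algebraically closed field of characteristic zero. Then every fiber of a general linear projection $B\to\PP^{a+1}$ has at most $a+1$ distinct points.
\end{theorem}

Let $q$ be $a$-admissible for $d$, and write $d=s\,q^a+a!\,\delta$ as in \eqref{adm}. Since $q$ divides $d$ and is prime to $a!$, it divides $\delta$. Let $(A_i,L_i)$, $1\le i\le r$, be abelian varieties of dimension $a$ with very ample line bundles of type $(1,\dots,1,\delta)$. Theorem \ref{mather} gives finite morphisms
\begin{equation}\label{maps}
\nu_0:\PP^a\to\PP^{a+1},\quad \nu_0^*\CO(1)=\CO(q),\qquad
\nu_i:A_i\to\PP^{a+1},\quad \nu_i^*\CO(1)=L_i,
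\end{equation}
whose fibers have at most $a+1$ points. Let $\varphi$ and $\psi_i$ be equations of the divisors $\nu_{0*}[\PP^a]$ and $\nu_{i*}[A_i]$. They have degrees $q^a$ and $a!\,\delta$. So
\begin{equation}\label{forms}
f_i=\varphi^s\psi_i
\end{equation}
is a form of degree $d$ in $a+2$ variables, whose zero set $X_i$ is contained in $\nu_0(\PP^a)\cup\nu_i(A_i)$. Each $X_i$ is a hypersurface of the kind used in \cite{Pa}. The next lemma extends Koll\'ar's lifting argument to their products. We state it in any characteristic for later use.

\begin{lemma}\label{lift}
Suppose we are given, over an algebraically closed field, finite morphisms \eqref{maps} whose fibers have at most $a+1$ points, and hypersurfaces $X_i$ with support in $\nu_0(\PP^a)\cup\nu_i(A_i)$. Assume that $q$ is prime to $(a+1)!$ and invertible in the field. If the family $(A_i,L_i)$ is $q$-divisible, then so is the family $(X_i,H_i)$.
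\end{lemma}

\begin{proof}
Let $W\subset X_I$ be a subvariety of dimension $|I|$. As $W$ is irreducible, there is a partition $I=I'\sqcup I''$ such that $W$ lies in the image of the product map
$$
\nu:A_{I'}\times(\PP^a)^{I''}\longrightarrow(\PP^{a+1})^I .
$$
Write $\nu$ as a composition of $|I|$ maps, each of which changes only one factor. These maps are finite and their fibers have at most $a+1$ points. Choose a subvariety $W'$ of the source with $\nu(W')=W$. Then $W'\to W$ is a composition of finite maps of separable degree at most $a+1$. So its degree $e$ is prime to $q$.

Let $\theta_i$, $i\in I''$, be the hyperplane classes of the factors $\PP^a$. Let $\alpha\in\CH_{|I'|}(A_{I'})$ be the pushforward of $[W']\cdot\theta_{I''}$. The projection formula gives
$$
e\,\deg(W\cdot H_I)=\deg(W'\cdot\nu^*H_I)=q^{|I''|}\deg(\alpha\cdot L_{I'}).
$$
The last expression is divisible by $q^{|I|}$, hence so is $\deg(W\cdot H_I)$.
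\end{proof}

The last step is the usual specialization argument.

\begin{lemma}\label{special}
Let $X\subset\PP^N$ be any complex hypersurface of degree $d$, and let $Y\subset\PP^{n+1}$ be a very general one, where $n+1\le N$. Then $\ind_k(X)$ divides $\ind_k(Y)$ for $1\le k\le n$.
\end{lemma}

\begin{proof}
The relative Hilbert scheme of the universal hypersurface has proper components. So the hypersurfaces of degree $d$ in $\PP^{n+1}$ that contain a subscheme with a given Hilbert polynomial form a closed set. Take $Y$ outside all of these sets that are proper. If $Z\subset Y$ is a subvariety of dimension $k$, then every hypersurface of degree $d$ in $\PP^{n+1}$ contains a subscheme with the Hilbert polynomial of $Z$, and hence a $k$-cycle of degree $\deg Z$. This applies to a general linear section $X\cap\PP^{n+1}$.
\end{proof}

\begin{theorem}\label{main}
Let $a\ge3$, and let $q$ be $a$-admissible for $d$. Let $n\ge1$, and let $Y\subset\PP^{n+1}$ be a very general complex hypersurface of degree $d$. Then $q$ divides the degree of every subvariety of $Y$ of dimension
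$$
k\ge k_a(n)=2\left\lceil\frac{n+2}{a+2}\right\rceil-1 .
$$
This inequality holds in particular if $k\ge 2n/a$.
\end{theorem}

\begin{proof}
Put $r=\lceil(n+2)/(a+2)\rceil$. By Proposition \ref{hodge} and Theorem \ref{dhs}, there is a $q$-divisible family of $r$ abelian varieties with very ample line bundles of type $(1,\dots,1,\delta)$. By Lemma \ref{lift}, the forms \eqref{forms} define a $q$-divisible family of hypersurfaces. Let $X\subset\PP^{r(a+2)-1}$ be their Thom--Sebastiani sum. By Theorem \ref{sum}, $q$ divides $\ind_k(X)$ for $k\ge2r-1$. Since $r(a+2)-1\ge n+1$, Lemma \ref{special} gives the first assertion.

For the second, note that $r\le\lceil n/a\rceil$. If $k\ge2n/a$, then $k>2\lceil n/a\rceil-2\ge2r-2$.
\end{proof}

\section{Hypersurfaces over $\QQ$}\label{arithmetic}

A countable union of proper closed subsets may contain all the rational points. To get around this we specialize to positive characteristic. This is the strategy of Hassett--Tschinkel and of Totaro \cite{To}, who treated the case of one abelian threefold. Abelian varieties over finite fields have more algebraic classes than very general ones, so Proposition \ref{hodge} needs a substitute. The point is that its proof used invariance only under the torus $\TT^r$, and a Frobenius element can be chosen close to this torus.

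We use the following consequence of Hilbert's irreducibility theorem.

\begin{theorem}[{Serre \cite[\S10.6]{Se}, see also \cite{No}}]\label{serre}
Let $S$ be a smooth geometrically connected scheme of finite type over a number field, and let $\rho:\pi_1(S)\to\GL_m(\ZZ_p)$ be a continuous representation. Then $S$ has a closed point such that the image of the absolute Galois group of its residue field is open in the image of $\rho$.
\end{theorem}

Let $q$ be $a$-admissible for $d$, let $p$ be the prime dividing $q$, and let $\delta$ be as in \eqref{adm}. Note that $p\ge5$.

\begin{proposition}\label{frobenius}
For every $r\ge1$ there are a number field $K$, polarized abelian varieties $(A_i,L_i)_{1\le i\le r}$ of dimension $a$ and type $(1,\dots,1,\delta)$ over $K$, and finite morphisms \eqref{maps} over $K$, with the following properties.

(i) The geometric fibers of these morphisms have at most $a+1$ points.

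(ii) There are infinitely many places of $K$ with prime residue field $\FF_\ell$ at which the $(A_i,L_i)$ have good reduction and the reductions form a $q$-divisible family over $\overline\FF_\ell$.
\end{proposition}

\begin{proof}
Let $S$ be a geometrically connected component, over a number field, of a fine moduli space of polarized abelian varieties of type $(1,\dots,1,\delta)$ with level structure. By Theorem \ref{dhs} we can shrink $S$ so that the polarization is very ample on every geometric fiber. Consider the representation of $\pi_1(S^r)$ on $\bigoplus_i E_i$, where $E_i=H^2(A_i,\ZZ_p(1))$. The topological monodromy on $\Lambda^{\oplus r}$ is a congruence subgroup of $\Sp(\QQ)^r$. So the image of $\pi_1(S^r)$ contains the image of an open subgroup of $\Sp(\QQ_p)^r$.

By Theorem \ref{serre}, there is a point of $S^r$ over a number field $K$ such that the image $\CG$ of $\Gal(\overline K/K)$ also contains the image of an open subgroup of $\Sp(\QQ_p)^r$. Here we fix an embedding $\overline K\subset\CC$ and identify each $E_i$ with $\wedge^2\Lambda\otimes\ZZ_p$. This property of $\CG$ is preserved by finite extensions of $K$. So we may assume that the line bundles $L_i$ and morphisms \eqref{maps} satisfying (i) are defined over $K$, and that $\CG$ acts trivially modulo $p$.

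Put $E_I=\bigotimes_{i\in I}E_i$. Only finitely many nontrivial characters of $\TT^r$ occur in the spaces $E_I\otimes\QQ_p$. Choose an element of $\TT(\QQ_p)^r$ on which none of them takes the value $1$, and so close to the identity that it defines an element $\sigma_0\in\CG$. The class $u_I$ of \eqref{uI} has no component of weight zero. Hence every $\sigma_0$-invariant linear form on $E_I$ vanishes on $u_I$.

The set
$$
\{(\sigma,\lambda)\in\CG\times\Hom(E_I,\ZZ_p)\ |\ \lambda\circ\sigma=\lambda,\ \ \lambda(u_I)\notin q^{r}\ZZ_p\}
$$
is compact, and its projection to $\CG$ does not contain $\sigma_0$. So $\sigma_0$ has an open neighborhood $\CU\subset\CG$ with the following property:
\begin{equation}\label{near}
\sigma\in\CU,\quad\lambda\in\Hom(E_I,\ZZ_p),\quad\lambda\circ\sigma=\lambda
\quad\Longrightarrow\quad\lambda(u_I)\in q^r\ZZ_p ,
\end{equation}
for all nonempty $I$.

The places of $K$ with prime residue field have density one. By Chebotarev's theorem, infinitely many of them have an extension to $\overline K$ whose Frobenius element $\sigma$ lies in $\CU$. Take such a place of good reduction, with residue field $\FF_\ell$, $\ell\ne p$. Let $\overline A_i$ be the reductions over $\overline\FF_\ell$. Smooth proper base change identifies $E_i$ with $H^2(\overline A_i,\ZZ_p(1))$, compatibly with the classes $L_i$ and with the Frobenius.

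Let $\alpha\in\CH_{|I|}(\overline A_I)$. Integration over $\alpha$ is a linear form $\lambda:E_I\to\ZZ_p$. Since $\alpha$ is defined over a finite field, $\lambda$ is invariant under $\sigma^N$ for some $N\ge1$. As $\sigma\equiv1\pmod p$ and $p$ is odd, we have $\sigma=\exp(N^{-1}\log\sigma^N)$ on $E_I$. So $\lambda$ is invariant under $\sigma$. By \eqref{uI} and \eqref{near},
$$
\deg(\alpha\cdot L_I)=\lambda(u_I)+\lambda\Big(\bigotimes_{i\in I}(L_i-\tau_i)\Big)\in q^r\ZZ_p+\delta^{|I|}\ZZ_p\subset q^{|I|}\ZZ_p .
$$
This proves (ii).
\end{proof}

\begin{corollary}\label{finite}
For every $n\ge1$ there are infinitely many primes $\ell$ for which some hypersurface of degree $d$ in $\PP^{n+1}_{\FF_\ell}$ has the following property: all its subvarieties over $\overline\FF_\ell$ of dimension at least $k_a(n)$ have degree divisible by $q$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{frobenius} with $r=\lceil(n+2)/(a+2)\rceil$. Define the forms \eqref{forms} over $K$, and let $X$ be their Thom--Sebastiani sum. Choose a linear subspace $\PP^{n+1}\subset\PP^{r(a+2)-1}$ over $K$ which is not contained in $X$.

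At all but finitely many places, the morphisms \eqref{maps} reduce to finite morphisms whose geometric fibers have at most $a+1$ points, the forms $\varphi$ and $\psi_i$ reduce to equations of their images, and the reduction of $\PP^{n+1}$ is not contained in that of $X$. Indeed, these conditions are constructible. Take such a place as in Proposition \ref{frobenius} (ii), with $\ell\ne p$. By Lemma \ref{lift} and Theorem \ref{sum}, the reduction of $X$ has the required property. Hence so does the reduction of $X\cap\PP^{n+1}$.
\end{proof}

\begin{theorem}\label{overQ}
Let $a\ge3$ and $d,n\ge1$. There is a smooth hypersurface $Y\subset\PP^{n+1}_\QQ$ of degree $d$ such that the degree of every subvariety of $Y_\CC$ of dimension at least $k_a(n)$ is divisible by all the prime powers that are $a$-admissible for $d$.
\end{theorem}

\begin{proof}
For each admissible $q$ choose a prime $\ell_q$ and a form $F_q$ over $\FF_{\ell_q}$ as in Corollary \ref{finite}, with the $\ell_q$ pairwise distinct. The integral forms that reduce to $F_q$ modulo $\ell_q$ for all $q$ make up a coset of a sublattice of finite index. This coset is Zariski dense, so it contains a form defining a smooth hypersurface $Y$ over $\QQ$.

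Let $Z\subset Y_\CC$ be a subvariety of dimension $k\ge k_a(n)$. Consider the Hilbert scheme of subschemes, with the Hilbert polynomial of $Z$, of the integral model of $Y$. It is proper over $\ZZ$ and has a complex point, so it has a point over each $\overline\FF_{\ell_q}$. Thus the hypersurface $F_q=0$ contains a $k$-cycle of degree $\deg Z$, and $q$ divides $\deg Z$.
\end{proof}

\begin{remark}
For $k<n/2$ the group $H^{2n-2k}(Y_{\overline\QQ},\ZZ_p(n-k))$ is identified with $\ZZ_p$ by the degree, and the Galois action on it is trivial. So if some power of $p$ is $a$-admissible for $d$, the hypersurface of Theorem \ref{overQ} violates the $p$-adic integral Tate conjecture for all $k$ with $k_a(n)\le k<n/2$. Note also that Theorem \ref{overQ} and Lemma \ref{special} give a second proof of Theorem \ref{main}.
\end{remark}

\section{Admissible degrees}\label{degrees}

We now make the hypothesis on $d$ explicit. The arithmetic is the same as in \cite{Pa}, with the dimension of the hypersurface replaced by the number $a$. In this section $Y\subset\PP^{n+1}$ is either a very general complex hypersurface of degree $d$, or the complexification of one given by Theorem \ref{overQ} for the value of $a$ in question.

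\begin{lemma}\label{large}
Let $p>a+1$ be a prime dividing $d$, and let $q$ be the largest power of $p$ dividing $d$. If $d\ge a!\,(q^a+2^a)$, then $q$ is $a$-admissible for $d$.
\end{lemma}

\begin{proof}
As $q$ is prime to $a!$, there is an $s$ with $0\le s<a!$ and $s\,q^a\equiv d\pmod{a!}$. Then $\delta=(d-s\,q^a)/a!$ is an integer greater than $2^a$.
\end{proof}

\begin{corollary}\label{full}
For every $\varepsilon>0$ there is a set of degrees $d$ of positive lower density such that, for all $n\ge1$, every subvariety of $Y$ of dimension at least $\varepsilon n$ has degree divisible by $d$.
\end{corollary}

\begin{proof}
Fix $a\ge\max(3,2/\varepsilon)$. Consider the integers $d$ that are prime to $(a+1)!$ and all of whose prime power divisors are at most $d^{1/(a+1)}$. By \cite[Section 4]{Pa}, they have positive lower density. If such a $d$ is large enough, then $d\ge a!\,(d^{a/(a+1)}+2^a)$. By Lemma \ref{large}, $d$ is then a product of pairwise coprime $a$-admissible prime powers. Since $\varepsilon n\ge2n/a$, Theorems \ref{main} and \ref{overQ} apply to each of them.
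\end{proof}

\begin{corollary}\label{ihc}
For every $\varepsilon>0$ there is a set of degrees $d$ of density one such that, for all $n$ and all $k$ with $\varepsilon n\le k<n/2$, the generator of $H_{2k}(Y,\ZZ)$ is not algebraic.
\end{corollary}

\begin{proof}
Fix $a\ge\max(3,2/\varepsilon)$. It suffices to show that the integers without an $a$-admissible divisor have density zero. Let $\Pi$ be a finite set of primes greater than $a+1$. By Lemma \ref{large}, a large integer $d$ has an admissible divisor as soon as $p\mid d$ and $p^2\nmid d$ for some $p\in\Pi$. The other integers have density
$$
\prod_{p\in\Pi}\Big(1-\frac1p+\frac1{p^2}\Big),
$$
which tends to zero as $\Pi$ grows.
\end{proof}

\begin{example}\label{small}
Take $a=3$, so that $k_3(n)=2\lceil(n+2)/5\rceil-1$. Since $60=6\cdot10$, the prime $5$ is admissible for $d=60$. For instance, on a very general Fano hypersurface of degree $60$ and dimension $98$, the integral Hodge conjecture fails for cycles of each dimension from $39$ to $48$.

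For $d=7315=5\cdot7\cdot11\cdot19$ we have
$$
d=5\cdot5^3+6\cdot1115=7^3+6\cdot1162=5\cdot11^3+6\cdot110=19^3+6\cdot76 .
$$
So all four primes are admissible, and $\ind_k(Y)=7315$ whenever $k_3(n)\le k\le n$.
\end{example}

\begin{example}
Let $a\ge3$, and let $d=a!\,\delta$, where $\delta>2^a$ is prime to $(a+1)!$. Then \eqref{adm} holds with $s=0$. Hence $\delta$ divides $\ind_k(Y)$ whenever $2n/a\le k\le n$.
\end{example}

\end{document}
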